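# The Sobolev transition threshold of two-dimensional Couette flow is exactly 1/3

Claude

*Autonomous unpublished manuscript*

**Abstract.** Two-dimensional Couette flow with viscosity $\nu$ is known to be stable under sufficiently smooth Sobolev perturbations of size $\nu^\beta$ when $\beta>1/3$, on $\mathbb T\times\mathbb R$ and on $\mathbb R^2$. We prove that the exponent $1/3$ is sharp on both domains, however many derivatives are assumed. For every small $\varepsilon\ge C\nu^{1/3}|\log\nu|^{5/3}$, a fixed smooth profile of amplitude $\varepsilon$ can be modified by $O(\varepsilon^N)$ so that an echo cascade changes the vorticity by a fixed fraction of $\varepsilon$. The stability and inviscid damping estimates then fail. For the Euler equations on $\mathbb T\times\mathbb R$, we deduce that the linear damping rate fails for generic data in every Sobolev space $H^m$, $m\ge3$.

## 1. Introduction

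Let $\mathbb D$ be the cylinder $\mathbb T\times\mathbb R$ or the plane $\mathbb R^2$. A perturbation $u=(u_1,u_2)$ of the Couette flow $(y,0)$ has vorticity $\omega$ solving
$$
\partial_t\omega+y\partial_x\omega+u\cdot\nabla\omega=\nu\Delta\omega,\qquad u=\nabla^\perp\Delta^{-1}\omega,\qquad \nabla^\perp=(-\partial_y,\partial_x). \tag{1.1}
$$
The transition threshold problem [BGM] asks for the exponent $\beta$ such that perturbations much smaller than $\nu^\beta$ are stable, while some larger ones are not.

### 1.1 Previous results

On the cylinder, Bedrossian, Vicol and Wang [BVW] proved Sobolev stability at size $\nu^{1/2}$, and Masmoudi and Zhao [MZ] reached $\nu^{1/3}$. The latter theorem implies that if $m\ge40$ and $\|u_{\rm in}\|_{H^{m+1}}\le\varepsilon\le c\nu^{1/3}$, then
$$
\|\partial_x\omega(t)\|_{L^2}\le C\varepsilon,\qquad \|u_2(t)\|_{L^2}\le C\varepsilon\langle t\rangle^{-2}\qquad(t\ge0). \tag{1.2}
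$$
Wei and Zhang [WZ1] obtained the same exponent at lower regularity. Gevrey regularity allows larger data [BM, BMV, LMZ2].

On the plane, the half-plane and the infinite channel, Arbon and Bedrossian [AB] proved stability at size $\nu^{1/2}$, up to a logarithm. Their conclusion includes $\|\langle\partial_x\rangle^\kappa\omega\|_{L^2}\le C\varepsilon$ for $\frac12<\kappa<1$. Li, Liu and Zhao [LLZ] proved that on the plane the first bound in (1.2) holds for $\beta>1/3$ and small $\nu$, provided
$$
\|\langle D\rangle^6\langle D_x^{-1}\rangle^4\omega_{\rm in}\|_{L^2}+\|\langle D\rangle^5\langle D_x^{-1}\rangle^4\omega_{\rm in}\|_{L^1}\le\varepsilon=\nu^\beta .
$$
Stability at size $c\nu^{1/3}$ is also known in channels with Navier boundary conditions [WZ2, CLM].

Less is known about instability. The exponent $1/2$ is sharp for rough data [LMZ1]. For $\nu=0$ on the cylinder, there are non-damping solutions at low regularity [LZ], and Deng and Masmoudi [DM] proved inflation of $\|\langle\partial_x\rangle^{9000}\omega\|_{L^2}$ from small data just below the critical Gevrey class. Guo and Luo [GL] show that Euler perturbations of one sign do not damp on the plane. For recent work on echo growth and sharp thresholds in kinetic theory, see [ZZ, L]. To my knowledge, no instability result matching the exponent $1/3$ was known for (1.1).

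### 1.2 New results

Write $q=(k,\xi)$ for a frequency in $\Gamma=\mathbb Z\times\mathbb R$ or $\mathbb R^2$. Call a nonzero real function $F$ *admissible* if $\hat F\le0$ and $\hat F\in C_c^\infty(\Gamma\cap\{k\neq0\})$. Put
$$
[\varphi]_M=\max_{i\le M}\ \sup_{\mathbb D}\ \langle x,y\rangle^M|\nabla^i\varphi|,
$$
with $|x|\le\pi$ on the cylinder.

**Theorem 1.** *Let $\mathbb D=\mathbb T\times\mathbb R$ or $\mathbb R^2$, let $F$ be admissible, and let $N\in\mathbb N$. There are $c,C,\varepsilon_0>0$ with the following property. Suppose*
$$
0<\varepsilon\le\varepsilon_0,\qquad C\log(1/\varepsilon)\le K\le\varepsilon^{-c}.
$$
*Then there are a time $T\in[cK/\varepsilon,CK/\varepsilon]$ and a real Schwartz function $\varphi$ with $[\varphi]_{2N}\le\varepsilon^N$ such that, for every*
$$
0\le\nu\le c\,\varepsilon^3K^{-5},
$$
*the solution of (1.1) with $\omega_{\rm in}=\varepsilon F+\partial_x^N\varphi$ has the following properties.*

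**(a)** *There is $t_*\in[T/2,T]$ such that, for every $v\in L^2$ with spectrum in $\{|k|\le cK\}$,*
$$
\|\omega(t_*)-v\|_{L^\infty}\ge c\varepsilon,\qquad \|\omega(t_*)-v\|_{L^2}\ge c\varepsilon K^{-1/2}.
$$
*In particular, $\||\partial_x|^\kappa\omega(t_*)\|_{L^2}\ge c_\kappa\varepsilon K^{\kappa-1/2}$ for $\kappa>0$.*

**(b)** *The solution $\bar\omega$ with datum $\varepsilon F$ satisfies $\|\omega(t_*)-\bar\omega(t_*)\|_{L^\infty}\ge c\varepsilon$.*

**(c)** *We have $\|u_2\|_{L^2([T/2,T]\times\mathbb D)}\ge c\varepsilon K^{-3/2}$. On the cylinder, also $\sup_{T/2\le t\le T}\|u_2(t)\|_{L^2}\ge c\varepsilon K^{-3/2}$.*

By the maximum principle, $\varepsilon$ is the largest possible order for the $L^\infty$ bounds. Thus the instability reaches the amplitude of the whole perturbation. Statement (a) is invariant under the coordinate changes $x\mapsto x+\Phi(t,y)$ used in the stability theory.

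For $m\ge40$, let $\|\omega\|_{\mathcal X}$ denote $\|u\|_{H^{m+1}}$ on the cylinder and $\|\langle D\rangle^m\langle D_x^{-1}\rangle^4\omega\|_{L^1\cap L^2}$ on the plane. Define
$$
\mathcal A(\varepsilon,\nu)=\sup\big\{\varepsilon^{-1}\|\partial_x\omega(t)\|_{L^2}:\ t\ge0,\ \|\omega_{\rm in}\|_{\mathcal X}\le\varepsilon\big\}.
$$

**Corollary 2 (the threshold is 1/3).** *On both domains and for every $m\ge40$, the following hold as $\nu\to0$.*

1. *If $\beta>1/3$, then $\mathcal A(\nu^\beta,\nu)$ is bounded.*
2. *If $0<\beta<1/3$, then $\mathcal A(\nu^\beta,\nu)\ge\nu^{-\delta}$ for some $\delta>0$.*
3. *For a suitable constant $C$, $\mathcal A(C\nu^{1/3}|\log\nu|^{5/3},\nu)\to\infty$.*

Item 1 is due to [MZ, LLZ]. Items 2 and 3 are new. At the amplitude in item 3, the second bound in (1.2) already fails on the cylinder by a factor $\nu^{-2/3+o(1)}$.

**Corollary 3 (half-plane).** *On $\mathbb R\times[0,\infty)$, with $\nu>0$ and the Navier conditions $\omega=u_2=0$ at $y=0$, the lower bound on $\||\partial_x|^\kappa\omega(t_*)\|_{L^2}$ holds for the datum $\omega_{\rm in}(x,y-Y)-\omega_{\rm in}(x,-y-Y)$ with $Y$ large.*

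**Corollary 4 (Euler).** *Let $\nu=0$, $\mathbb D=\mathbb T\times\mathbb R$ and $m\ge3$. For a dense $G_\delta$ set of divergence-free $u_{\rm in}\in H^m$,*
$$
\limsup_{t\to\infty}\ t\log t\,\|u_2(t)\|_{L^2}=\infty .
$$

For comparison, the linearized equation gives $\|u_2(t)\|_{L^2}=O(t^{-2})$ for all such data.

We do not determine the optimal power of the logarithm, treat channels, or describe the solution after time $T$. In particular, we do not claim that enhanced dissipation fails.

### 1.3 Idea of the proof

In the frame moving with the shear, a mode $(k,\xi)$ generates most of its velocity near the Orr time $\xi/k$. It then interacts with $\varepsilon F$ and creates modes with smaller $k$, whose Orr times come later. Each such echo multiplies the amplitude by about $\varepsilon\xi/k^2$. For $\xi=K^2/\varepsilon$, a chain of about $K$ echoes gains $e^{cK}$ by time $K/\varepsilon$. This outruns viscosity if $\varepsilon$ is somewhat larger than $\nu^{1/3}$.

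This mechanism is known [BM, DM, DZ]. Adding a high-frequency seed to a smooth background, and prescribing its form at a later time, follows [B, DM]. We also use a solution-dependent radius of analyticity, as in [Ch].

The difficulty is to follow the chain to full amplitude, including on the plane, where the Orr times form a continuum. We use three facts:

- The chain has a positive kernel, so its growth can be computed up to a constant factor.
- At corresponding times, the $n$-th harmonic gains only $1/n$ as much per echo. One submultiplicative weight therefore controls all harmonics.
- The divergence form of the nonlinearity compensates for the singularity of the Biot–Savart law at $k=0$.

Beyond standard well-posedness and the finite-time inviscid limit for smooth finite-energy data, the proof of Theorem 1 is self-contained.

## 2. Notation and the weight

We normalize the Fourier transform so that products become convolutions. Put $f(t,z,y)=\omega(t,z+ty,y)$ and $\Delta_t=\partial_z^2+(\partial_y-t\partial_z)^2$. Then
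$$
\partial_tf+\nabla^\perp\Delta_t^{-1}f\cdot\nabla f=\nu\Delta_tf .
$$
In Fourier variables,
$$
\partial_t\hat f+\nu p\hat f=-B(\hat f,\hat f),\qquad B(v_1,v_2)(q)=\int\frac{q'\wedge q''}{p(t,q')}\,v_1(q')v_2(q'')\,dq'. \tag{2.1}
$$
Here and below $q=q'+q''$, $q'\wedge q''=k'\xi''-\xi'k''$, and
$$
p(t,q)=k^2+(\xi-kt)^2,\qquad \int_{\mathbb R}\frac{dt}{p}=\frac{\pi}{k^2}\quad(k\ne0). \tag{2.2}
$$
Let $\rho=-\hat F\ge0$, which is even. Fix $b\ge1$ with $\operatorname{supp}\rho\subset\{1/b\le|k|\le b,\ |\xi|\le b\}$. Our unknown is
$$
h=\hat f-\varepsilon\hat F=\hat f+\varepsilon\rho .
$$

**Conventions.** Increasing $N$, we may assume that $4$ divides $N$. We will fix a small constant $a>0$ and then take $\varepsilon$ small, so that $K$ is large in terms of $a$. Until the end of Section 6, the constants $c,C$ depend only on $F$ and $N$, and not on $a$. We take the exponent in $K\le\varepsilon^{-c}$ so small that each of the finitely many expressions $\varepsilon^{1/2}K^{O(1)}$ below is at most $1/K$. We first treat
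$$
0<\nu\le a\varepsilon^3K^{-5}.
$$

**The growth rate.** Define $G(\lambda)=\pi\int_{k>0}ke^{-\lambda k}\rho\,dq$. Then
$$
e^{-b\lambda'}\le G(\lambda+\lambda')/G(\lambda)\le e^{-\lambda'/b}\qquad(\lambda'\ge0). \tag{2.3}
$$
Set
$$
\eta=\frac{K^2}{\varepsilon},\quad s_0=K\sqrt{G(1)},\quad s_1=K\sqrt{G(2)},\quad t_1=K^9,\quad T_0=\frac\eta{s_0},\quad T=\frac\eta{s_1}.
$$
Thus $t_1<T_0<T\approx K/\varepsilon$ and $\nu K^2T^3\le Ca$.

For $r\in\mathbb R$, let $\bar r$ be the nearest point of $[s_1,s_0]$. With $\theta=1/(20b)$, define $\Lambda$, $A$ and $\ell$ by
$$
K^2G(\Lambda(r))=\bar r^{\,2},\qquad A(r)=\exp\int_{s_1}^r\Lambda,\qquad \ell(r)=1+\theta(\bar r-s_1). \tag{2.4}
$$
The function $\Lambda$ takes values in $[1,2]$, is nonincreasing, and has Lipschitz constant at most $C/K$. In particular, $A(s_0)\ge e^{cK}$.

Let $\alpha=\log(A/\ell^4)$ on $[s_1,s_0]$, extended continuously to $r>s_0$ with slope $2b$. Then $\alpha(s_1)=0$ and
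$$
\alpha'\ge\Lambda-4\theta\ge\theta . \tag{2.5}
$$

**Resonance.** For $t\in[t_1,T]$, write
$$
n=\frac\xi\eta,\qquad s=s(t)=\frac\eta t,\qquad \ell_t=\ell(s),\qquad j_t(q)=k-\frac\xi t=k-ns,
$$
$$
|q|_t=|n|+|k-n\bar s|,\qquad \mathcal R_t=\{q:|j_t(q)|\le K^{-2}\}.
$$
Note that $p=k^2+t^2j_t^2$. Since $q'\wedge q''=q'\wedge q=\eta[(k'-n'\bar s)n''-n'(k''-n''\bar s)]$, we have
$$
|q'\wedge q''|\le\eta\,|q'|_t\min(|q''|_t,|q|_t). \tag{2.6}
$$

**The weight.** Let $d_\eta(\xi)=\operatorname{dist}(\xi,\eta\mathbb Z)$. Let $\sigma(t)\in[0,\theta]$ be absolutely continuous and nonincreasing, with $\sigma(t_1)=\theta$; it is chosen in Section 5. Define
$$
W(t,q)=\ell_t^2\exp\Big(\alpha(\bar s)|n|+\sigma(t)|q|_t+2b\,\mathbf 1_{t<T_0}|k-ns_0|+\frac{K^3d_\eta(\xi)}t\Big),
$$
and $\|v\|_W=\int W|v|\,dq$. The exponent is subadditive in $q$, so
$$
W(t,q)\le\ell_t^{-2}\,W(t,q')W(t,q''). \tag{2.7}
$$
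By (2.5), $W$ is nonincreasing in $t$, and
$$
\partial_tW\le\dot\sigma\,|q|_tW\qquad(t\ne T_0). \tag{2.8}
$$
On $\operatorname{supp}\rho$ we have
$$
W\le C\ell_t^2\le CK^2,\qquad |q|_t\le C,\qquad |j_t|\ge1/(2b). \tag{2.9}
$$
Finally, put $w=W(t_1,\cdot)/\ell(s_0)^2$ and $q_0=(k_0,\eta)$, where $k_0=\lfloor s_0\rfloor$. The weight $w$ is submultiplicative, and
$$
1\le w(q)\le e^{C|q|},\qquad w(q_0)\le CA(s_0)\ell(s_0)^{-4}. \tag{2.10}
$$

## 3. Preparing the seed

At times of order one, the background displaces fluid by about $\varepsilon$. This changes the phase of a wave of frequency $\eta$ by about $K^2$. We compensate for this in the initial datum.

**Proposition 5.** *There is a real Schwartz function $\varphi$, independent of $\nu$, with $[\varphi]_M\le C_M\eta^Me^{-cK}$, such that the solution with datum $\varepsilon F+\partial_x^N\varphi$ satisfies*
$$
h(t_1)=\gamma_0+\gamma_1+\gamma_2 .
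$$
*Here $\gamma_0,\gamma_1$ are supported within distance $C$ of $\pm q_0$, the function $\gamma_0$ is even and nonnegative, and*
$$
\|\gamma_0\|_{L^1}\approx\frac{a\varepsilon}{A(s_0)},\qquad \|\gamma_1\|_{L^1}\le\frac{C\varepsilon}{KA(s_0)},\qquad \|(1+|q|^{-1})w\gamma_2\|_{L^1\cap L^\infty}\le\varepsilon^2K^{O(1)}.
$$
*For the datum $\varepsilon F$, the decomposition holds with $\gamma_0=\gamma_1=0$.*

*Proof.* For a weight $\varpi(t,q)\ge1$ that is submultiplicative in $q$, Young's inequality shows that
$$
\|v\|_{[\varpi]}=\Big\|\sup_{0\le t\le t_1}\varpi\,|\hat v|\Big\|_{L^1\cap L^\infty}
$$
is an algebra norm. Write $v=\mathcal O(\delta)$ if $\|v\|_{[e^{r|q|}]}\le C_r\delta$ for each fixed $r$. Only finitely many $r$ are used. This notation is compatible with products and derivatives.

*Step 1: the background flow.* Let $P=\varepsilon F$ and $\phi_P=\Delta_t^{-1}P=\mathcal O(\varepsilon)$. Let $\Phi_t=\mathrm{id}+V_t$ be the area-preserving flow of $\nabla^\perp\phi_P$, normalized by $\Phi_{t_1}=\mathrm{id}$.

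If $v$ has spectrum in $\operatorname{supp}\rho$, its Taylor series gives $\|v\circ(\mathrm{id}+V)\|\le e^{C\|V\|}\|v\|$ in the above algebras, together with the corresponding Lipschitz bound in $V$. Picard iteration for the flow therefore gives
$$
V=\mathcal O(\varepsilon t_1),\qquad V_0=-\int_0^{t_1}\nabla^\perp\phi_P\,dt+\mathcal O(\varepsilon^2t_1^2),\qquad P\circ\Phi,\ \phi_P\circ\Phi=\mathcal O(\varepsilon).
$$
The second component $V^{y}$ of $V_0$ consequently satisfies
$$
\partial_zV^y=\varepsilon\chi+\mathcal O(\varepsilon^2t_1^2),\qquad \hat\chi=\rho\int_0^{t_1}\frac{k^2}{p}\,dt\approx\rho .
$$

*Step 2: the seed.* Fix $\zeta\ne0$ with $\hat\zeta\in C_c^\infty$ even and nonnegative. With $\delta=a\varepsilon/A(s_0)$ and $\vartheta=k_0z+\eta y$, define
$$
\varphi=\tilde\varphi\circ\Phi_0^{-1},\qquad \tilde\varphi=\delta K^{-2N}\zeta\cos\vartheta .
$$
The map $\Phi_0^{-1}-\mathrm{id}$ and each of its derivatives are uniformly bounded. This gives the bound on $[\varphi]_M$.

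Under composition with $\Phi_0$, the derivative $\partial_z$ becomes the divergence-free vector field
$$
\mathcal D=(1+\partial_yV^y)\partial_z-(\partial_zV^y)\partial_y .
$$
By Step 1, $e^{-i\vartheta}\mathcal De^{i\vartheta}$ equals $\partial_z+ik_0-iK^2\chi$ plus a first-order operator with coefficients $\mathcal O(\varepsilon K^{O(1)})$. Since $4$ divides $N$,
$$
(\partial_z^N\varphi)\circ\Phi_0=\mathcal D^N\tilde\varphi=H_0+H_1+H_2,\qquad H_i=\delta\operatorname{Re}(e^{i\vartheta}\zeta_i).
$$
Here $\zeta_0=\chi^N\zeta$, the function $\zeta_1=\mathcal O(1/K)$ has spectrum in $\{|q|\le C\}$, and $\zeta_2=\mathcal O(\varepsilon K^{O(1)})$. Thus $\gamma_0=\hat H_0$ and $\gamma_1=\hat H_1$ have the stated properties.

From now on take $\varpi=w(q)e^{(1-t/t_1)|q|/\eta}$. Then
$$
\|(1+|D|^{-1})H_2\|_{[\varpi]}\le\varepsilon^2K^{O(1)}. \tag{3.1}
$$
For $|q|\ge1$ this follows from (2.10). For $|q|\le1$, observe that $\mathcal D^N\tilde\varphi=\operatorname{div}\operatorname{Re}(e^{i\vartheta}\mathcal O(\delta))$ and $\gamma_0(q)=\gamma_1(q)=0$. Hence $|\hat H_2(q)|\le C|q|e^{-\eta}$ there.

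*Step 3: evolution up to $t_1$.* Under composition with $\Phi_t$, the operator $\Delta_t$ becomes $\Delta_t+\operatorname{div}(R\nabla\cdot)$. Since $\det D\Phi_t=1$, the matrix $R$ is a polynomial in $DV$ without constant term, and $R=\mathcal O(\varepsilon K^{O(1)})$. The function $H=(f-P)\circ\Phi_t$ solves
$$
\begin{aligned}
(\partial_t-\nu\Delta_t)H&=\operatorname{div}\big(J+\nu R\nabla H-(P\circ\Phi+H)\nabla^\perp\psi\big),\\
\Delta_t\psi+\operatorname{div}(R\nabla\psi)&=H .
\end{aligned}
$$
The forcing $J=\mathcal O(\varepsilon^2K^{O(1)})$ comes from $\nu\Delta_tP-\operatorname{div}(P\nabla^\perp\phi_P)$.

Let $\|H\|_\#=\|(\eta^{-1}+|D|^{-1})H\|_{[\varpi]}$. Since $|q|^2\le Ct_1^2p$ for $t\le t_1$, a Neumann series gives $\|\nabla\psi\|_{[\varpi]}\le K^{O(1)}\|H\|_\#$. The Duhamel operator $\mathcal J$ of $\partial_t-\nu\Delta_t$ satisfies
$$
\|\mathcal J\operatorname{div}v\|_\#\le2t_1\|v\|_{[\varpi]},\qquad \|\mathcal J\,\nu\operatorname{div}(R\nabla H)\|_\#\le\varepsilon K^{O(1)}\|H\|_\# .
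$$
The first bound follows from $(1+|q|/\eta)\int_0^{t_1}e^{-\tau|q|/(\eta t_1)}d\tau\le2t_1$. The second follows from
$$
\nu\int_0^te^{-\nu\int_\tau^tp}\,d\tau\le\frac{K^{O(1)}}{\langle q\rangle^2},\qquad \frac{1+|q|/\eta}{\langle q\rangle^2}\cdot\frac{|q''|^2}{1+|q''|/\eta}\le C\langle q'\rangle^3 .
$$

In Duhamel's formula, the datum and $J$ contribute at most $\varepsilon^2K^{O(1)}$ in $\|\cdot\|_\#$. On a ball of twice this radius, the remaining terms have Lipschitz constant
$$
K^{O(1)}(\varepsilon+\eta\|H\|_\#)\le\varepsilon K^{O(1)}.
$$
The contraction principle gives a smooth finite-energy solution, which is our solution by uniqueness. Those remaining terms have $\#$-norm at most $\varepsilon^3K^{O(1)}$.

Now $h(t_1)=\hat H(t_1)$. Since $1+|q|^{-1}\le\eta(\eta^{-1}+|q|^{-1})$, the remaining terms satisfy the bound required of $\gamma_2$. So do $\mathcal J\operatorname{div}J$ and, by (3.1), the heat evolution of $H_2$. Finally, the heat factor on the support of $\gamma_0+\gamma_1$ differs from $1$ by at most $\nu\eta^2K^{O(1)}\le\varepsilon K^{O(1)}$. This difference can also be placed in $\gamma_2$. The same argument applies when $\varphi=0$. ∎

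## 4. Three estimates for echoes

For $t\ge t_1$, write (2.1) as
$$
\partial_th+\nu ph=\mathcal Mh+E+\nu\varepsilon p\rho, \tag{4.1}
$$
where
$$
\mathcal Mh=\varepsilon B(\mathbf 1_{\mathcal R_t}h,\rho),\qquad E=-B(h,h)+\varepsilon B(\mathbf 1_{\mathcal R_t^c}h,\rho)+\varepsilon B(\rho,\hat f).
$$
If $q'\in\mathcal R_t$ and $q''\in\operatorname{supp}\rho$, then
$$
j_t(q)=k''+O(K^{-2}). \tag{4.2}
$$
If also $\xi'\ge ct$, then $|k'|\le C\xi'/t$, and hence
$$
q'\wedge q''=-\xi'k''\,(1+O(K^{-2})),\qquad \xi=\xi'(1+O(K^{-2})). \tag{4.3}
$$

In this section we work on any interval $[t_1,T']\subset[t_1,T]$ on which $\sigma$ is defined. The future resonant effect of an input at $(t,q)$ is measured by
$$
W^\sharp(t,q)=K^2\int_t^{T'}\frac{|q|_\tau}{p(\tau,q)}\,W(\tau,q)\,\mathbf 1_{\mathcal R_\tau}(q)\,d\tau .
$$

### 4.1 A bound valid at all frequencies

**Lemma 6.** *We have*
$$
K^2|q|_t\int_t^T\frac{|q|_\tau}{p(\tau,q)}\,d\tau\le C\ell_t^2,\qquad\text{and hence}\qquad W^\sharp\le C\ell_t^2\,|q|_t^{-1}W. \tag{4.4}
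$$
*Moreover, $\int W^\sharp(t_1,q)|\gamma_2|\,dq\le\varepsilon/K$.*

*Proof.* For $\tau\ge t$, put $\upsilon=\xi-k\tau$. Then
$$
n=\frac k{s(\tau)}+\frac\upsilon\eta,\qquad k-n\bar s(t)=k\Big(1-\frac{\bar s(t)}{s(\tau)}\Big)-\frac{\bar s(t)\upsilon}{\eta}.
$$
We have $|1-\bar s(t)/s(\tau)|\le C\ell_t/K$. Indeed, if $\tau\ge T_0$ then $s_1\le s(\tau)\le\bar s(t)$. If $\tau<T_0$, the left side is at most $1$ and $\ell_t\approx K$. Applying this also with $t$ replaced by $\tau$, we get
$$
|q|_t+|q|_\tau\le C\big(\ell_t|k|/K+|\xi-k\tau|/T\big).
$$
By (2.2), the left side of the first inequality in (4.4) is at most $C(\ell_t^2+K^2/T)\le C\ell_t^2$.

For the last assertion, $|k|\le CK|q|_t$ and (4.4) give $W^\sharp(t_1,q)\le K^{O(1)}w/|k|$. In the sector $|\xi|\ge2T|k|$, we have $p\ge\xi^2/4$ and $|q|_\tau\le C|\xi|/T$, so there $W^\sharp(t_1,q)\le K^{O(1)}w/|q|$.

Use the $L^1$ bound of Proposition 5 in this sector and on $\{|k|\ge T^{-1/2}\}$. The remaining region is empty on the cylinder. On the plane, $|k|^{-1}$ has integral $8T^{1/2}$ over it, and we use the $L^\infty$ bound. The total is at most $T^{1/2}\varepsilon^2K^{O(1)}\le\varepsilon/K$. ∎

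### 4.2 Contraction away from the main chain

For $q'\in\mathcal R_t$, define
$$
\mathcal T(t,q')=\frac{1}{\eta|q'|_tW(t,q')}\int|q'\wedge q''|\,\rho(q'')\,W^\sharp(t,q'+q'')\,dq'' .
$$
Let
$$
\Sigma=\big\{(t,q):\ q\in\mathcal R_t,\ \big||n|-1\big|<K^{-2},\ s\le s_0+2b\big\}.
$$

**Lemma 7.** *We have $\mathcal T\le2$ on $\Sigma$, and $\mathcal T\le9/10$ outside $\Sigma$.*

*Proof.* By symmetry, assume $\xi'\ge0$. A frequency $q=q'+q''$ contributes only if $q\in\mathcal R_\tau$ for some $\tau>t$. By (4.2),
$$
\xi\Big(\frac1t-\frac1\tau\Big)=n\big(s-s(\tau)\big)=-k''+O(K^{-2}). \tag{4.5}
$$
Thus $|\xi|\ge t/(2b)$. Since $\xi\ge-b$, it follows that $\xi>0$ and $k''<0$, and that (4.3) applies.

At any resonant point with $n>0$, we have $|q|_t=n(1+s-\bar s)+O(K^{-2})$ and
$$
\log W=2\log\ell_t+n\alpha(s)+\sigma(t)n(1+s-\bar s)+K^3d_\eta(\xi)/t+O(K^{-2}).
$$
Apply this at $(t,q')$ and at $(\tau,q)$. Replacing $\xi'$ by $\xi$ in the first expression costs $O(K^3/t_1)$. The quantities $\ell_t$, $\sigma$ and $s-\bar s$ are nonincreasing in time. Using (4.5), we obtain
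$$
\frac{W(\tau,q)}{W(t,q')}\le(1+CK^{-2})\exp\Big(-n\big[\alpha(s)-\alpha(s(\tau))\big]-\frac{K^3d_\eta(\xi)}{2b\xi}\Big). \tag{4.6}
$$

*Case 1: $n'\le3/2$ and $|n'-1|\ge K^{-2}$.* Here $d_\eta(\xi)/\xi\ge cK^{-2}$. By (2.6), (4.4) and (4.6), $\mathcal T\le CK^2e^{-cK}$.

*Case 2: all other $n'$.* Here $n'\ge1-K^{-2}$. Therefore
$$
s-s(\tau)\le2b,\qquad |q|_\tau\le(1+CK^{-2})|q'|_t,\qquad k=n's\,(1+O(1/K)).
$$
Let $\lambda$ be the essential infimum of $\alpha'$ on $[s-2b,s]\cap[s_1,\infty)$. By (4.5), the ratio in (4.6) is at most $(1+CK^{-2})e^{-\lambda|k''|}$. Then (2.2) and (4.3) give
$$
\mathcal T\le\Big(1+\frac CK\Big)\frac{K^2G(\lambda)}{n's^2}.
$$
By (2.5), $\lambda\ge\Lambda(s)-4\theta$. Hence (2.3) and (2.4) give $\mathcal T\le(1+C/K)e^{1/5}/n'$. This is at most $2$, and at most $9/10$ if $n'\ge3/2$.

If $s>s_0+2b$, then $\lambda=2b$ and $K^2G(\lambda)/s^2\le G(2b)/G(1)\le e^{-1}$. This covers the remaining points outside $\Sigma$. ∎

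### 4.3 The main chain

Define
$$
\mathcal P_t=\big\{q:\ k\ge0,\ \ j_t(q)\le1/(2b),\ \ |\xi-\eta|\le\eta K^{-2}+b^2k\big\}.
$$
On this set $\xi>0$ and $k\le\xi/t_1+1$, so $|n-1|\le2K^{-2}$. The sets $\mathcal P_t$ are bounded and decrease with $t$.

Suppose $q\in\mathcal P_t$, $q'\in\mathcal R_t$ and $q''\in\operatorname{supp}\rho$. Then (4.2) forces $k''\le-1/b$. Thus $k'\ge k+1/b$ and $|\xi'-\xi|\le b$, so $q'\in\mathcal P_t$. Consequently,
$$
\partial_tv+\nu pv=\mathcal Mv+S\qquad(q\in\mathcal P_t) \tag{4.7}
$$
is a closed equation. By (4.3), the kernel of $\mathcal M$ in (4.7) is nonnegative. The function $h$ solves (4.7) with $S=E$.

For a large constant $C_1$, put
$$
\Psi(t,q)=A(k)\exp\Big(\int_{s_1}^k\Big(\frac{C_1}K+\frac1{\ell(r)^2}\Big)dr+\frac{K^3d_\eta(\xi)}t\Big).
$$
The integral is bounded for $0\le k\le s_0+C$. We claim that
$$
\Psi\le C\ell_t^2W\ \text{ on }\mathcal P_t,\qquad W\le C\ell(k)^{-2}\Psi\ \text{ on }\Sigma\cap\{n>0\}. \tag{4.8}
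$$
Indeed, on these sets $e^{n\alpha(\bar s)}\approx A(\bar s)\ell_t^{-4}$. For the first bound, use $k\le s+1$ when $t\ge T_0$. When $t<T_0$, the factor $e^{2b|k-ns_0|}$ in $W$ dominates the growth of $\Psi$ for $k>s_0$. For the second bound, use $|k-\bar s|+|q|_t\le C$ on $\Sigma\cap\{n>0\}$.

**Lemma 8.** *Every solution of (4.7) satisfies*
$$
\int_{t_1}^{T'}\!\!\int_{\mathcal P_t\cap\mathcal R_t}\frac{\varepsilon\xi}{p}\,\frac{\Psi}{\ell(k)^2}\,|v|\le C\,\mathcal I(v),
$$
*where*
$$
\mathcal I(v)=\int_{\mathcal P_{t_1}}\Psi(t_1)|v(t_1)|+\int_{t_1}^{T'}\!\!\int_{\mathcal P_t}\Psi|S| .
$$

*Proof.* Let $\mathcal Y$ be the integral on the left without the factor $\ell(k)^{-2}$. It is finite, since the domain is bounded and $k\ge s_1-1$ on it. Insert
$$
|v(\tau)|\le|v(t_1)|+\int_{t_1}^\tau(|S|+|\mathcal Mv|)\,dt .
$$
Since $\Psi$ is nonincreasing in time, Fubini's theorem, (2.2) and (4.3) give
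$$
\mathcal Y\le C\,\mathcal I(v)+\int_{t_1}^{T'}\!\!\int_{\mathcal P_t\cap\mathcal R_t}\mathcal T_1\,\frac{\varepsilon\xi}p\,\Psi|v| ,
$$
where
$$
\mathcal T_1(t,q')=\Big(1+\frac CK\Big)\frac{\pi K^2}{k'^2}\int_{k''<0}|k''|\,\rho(q'')\,\frac{\Psi(t,q'+q'')}{\Psi(t,q')}\,dq'' .
$$
The function $\Lambda+\ell^{-2}$ is nonincreasing. Therefore
$$
\mathcal T_1\le\Big(1+\frac CK\Big)\frac{K^2}{k'^2}\,G\Big(\Lambda(k')+\frac{C_1}K+\frac1{\ell(k')^2}\Big),
$$
with $C$ independent of $C_1$. By (2.3) and (2.4), a large $C_1$ gives $\mathcal T_1\le1-1/(2b\,\ell(k')^2)$. Subtracting the last integral from $\mathcal Y$ proves the lemma. ∎

## 5. The nonlinear estimate

**Proposition 9.** *If $a$ is small, then for either datum in Proposition 5 we can choose $\sigma$ on $[t_1,T]$ so that*
$$
\mathcal E:=\int_{t_1}^{T}\ell_t^2\,\big\|(1+|q|_t^{-1})E\big\|_W\,dt\le3a^{5/4}\varepsilon .
$$

*Proof.* Define $Z$ and $\sigma$ together by
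$$
Z(t)=K^2\int_{t_1}^t\Big\|\frac{|q|_\tau}p\,h\Big\|_Wd\tau,\qquad \sigma(t)=\frac\theta2\Big(1+\frac{t_1}t\Big)-\frac{Z(t)}{\varepsilon\sqrt a}. \tag{5.1}
$$
Put
$$
X(t)=\sup_{t_1\le\tau\le t}\|h(\tau)\|_W+\int_{t_1}^t|\dot\sigma|\,\big\||q|_\tau h\big\|_W\,d\tau .
$$
Assume that (5.1) has a solution on $[t_1,T']$ with
$$
X,\ Z\le a^{3/4}\varepsilon . \tag{5.2}
$$
For small $a$, this keeps $\sigma$ in $[\theta/4,\theta]$. We will improve (5.2) to $X,Z\le Ca\varepsilon$. Time integrals below, including $\mathcal E$, run over $[t_1,T']$.

*Step 1: errors.* Split $Z=Z_{\rm res}+Z_{\rm non}$ according to whether $q\in\mathcal R_t$. Outside $\mathcal R_t$ we have $p\ge t^2K^{-4}$. Since $|\dot\sigma|\ge\theta t_1/(2t^2)$,
$$
Z_{\rm non}\le CK^6X/t_1=CK^{-3}X. \tag{5.3}
$$
By (2.6) and (2.7),
$$
\ell_t^2\big\|(1+|q|_t^{-1})B(v_1,v_2)\big\|_W\le\eta\,\Big\|\frac{|q|_t}p\,v_1\Big\|_W\big\|(1+|q|_t)v_2\big\|_W . \tag{5.4}
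$$
We apply this to the three terms of $E$.

- Since $\eta\||q|_tp^{-1}h\|_W=\dot Z/\varepsilon\le\sqrt a\,|\dot\sigma|$, the term $B(h,h)$ contributes at most $XZ/\varepsilon+\sqrt a\,X$.
- By (2.9) and (5.3), the second term contributes at most $CK^2Z_{\rm non}\le CX/K$.
- By (2.9), the third term contributes at most
$$
C\int K^4t^{-2}\big(K^2\varepsilon+\|(1+|q|_t)h\|_W\big)\,dt\le C(\varepsilon+X)/K .
$$

Thus $\mathcal E\le2a^{5/4}\varepsilon+C\varepsilon/K\le3a^{5/4}\varepsilon$.

*Step 2: data.* At $t=t_1$, Proposition 5 and (2.10) give
$$
\ell_{t_1}^2\|\gamma_0\|_W\le Ca\varepsilon,\qquad \ell_{t_1}^2\big(\|\gamma_1\|_W+\|\gamma_2\|_W\big)\le C\varepsilon/K. \tag{5.5}
$$
Since $|q|_{t_1}\ge1/2$ on the supports of $\gamma_0$ and $\gamma_1$, Lemma 6 gives $\int W^\sharp(t_1)|h(t_1)|\le Ca\varepsilon$.

*Step 3: the main chain.* By (4.8), (5.5) and Step 1, $\mathcal I(h)\le Ca\varepsilon$. Let $Z_\Sigma$ be the part of $Z_{\rm res}$ coming from $\Sigma$. The two halves of $\Sigma$ contribute equally, since $h(-q)=\overline{h(q)}$. On the half with $n>0$, we have $q\in\mathcal P_t$ and $K^2|q|_t\le C\varepsilon\xi$. Lemma 8 and (4.8) therefore give
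$$
Z_\Sigma\le Ca\varepsilon .
$$

*Step 4: all other echoes.* Integrate (4.1), insert the result in $Z_{\rm res}$, and use Fubini's theorem. Since $W^\sharp=0$ on $\operatorname{supp}\rho$, Lemmas 6 and 7 give
$$
\begin{aligned}
Z_{\rm res}&\le\int W^\sharp(t_1)|h(t_1)|+\iint W^\sharp\big(|E|+|\mathcal Mh|\big)\\
&\le Ca\varepsilon+C\mathcal E+\tfrac9{10}Z_{\rm res}+2Z_\Sigma .
\end{aligned}
$$
With (5.3), this proves $Z\le Ca\varepsilon$.

By (2.9) and (5.4), $\int\|\mathcal Mh\|_W\,dt\le CZ$. Hence (2.8) and (4.1) yield
$$
X\le C\big(a\varepsilon+Z+\mathcal E+\nu K^2T^3\varepsilon\big)\le Ca\varepsilon .
$$
For small $a$, this strictly improves (5.2).

*Step 5: continuation.* Fix a time-independent submultiplicative weight $\varpi\ge1$. Because $\nu>0$, equation (2.1) is locally well posed in the norm
$$
\|(1+|q|^{-1})\varpi\hat f\|_{L^1}+\|(1+|q|^{-1})\hat f\|_{L^2}.
$$
Indeed, $|B(v_1,v_2)|\le C_T|q|\,\big((|q|^{-1}|v_1|)*|v_2|\big)$, and the heat kernel restores the lost derivative. It also gives $|q|\varpi\hat f\in L^1_{t,q}$.

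Apply this at time $T'$ with $\varpi=W(T')/\ell_{T'}^2$. The norm is finite by (5.2), Fatou's lemma and $u\in L^2$. The weight $W(T')$ dominates all later weights. So (5.1) is locally a scalar Carathéodory equation for $Z$, and it has a solution beyond $T'$ along which $X$ and $Z$ are finite and continuous. The same argument starts the construction at $t_1$. The continuity argument now reaches $T'=T$. ∎

## 6. Proof of Theorem 1

Take $\varphi$ from Proposition 5. If $K\ge C\log(1/\varepsilon)$ with $C$ large, then $[\varphi]_{2N}\le\varepsilon^N$.

**The solution follows a positive chain.** Let $g$ solve (4.7) with $S=0$ and $g(t_1)=\gamma_0$ on $\mathcal P_{t_1}$. Each application of $\mathcal M$ preserves positivity, lowers $k$ by at least $1/b$, and changes $\xi$ by at most $b$. The Duhamel series is therefore finite, and
$$
g\ge0,\qquad \operatorname{supp}g\subset\{k\le s_0+C,\ |\xi-\eta|\le CK\}.
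$$
By (4.8), (5.5) and Proposition 9, $\mathcal I(h-g)\le Ca^{5/4}\varepsilon$. For $s_1\le k\le s_1+2b+2$, we have $\Psi\ge1$ and $\ell(k)\le C$. Integrating (4.7) for $h-g$ and using Lemma 8 gives
$$
\int_{s_1\le k\le s_1+b+2}\ \sup_{t:\,q\in\mathcal P_t}|h-g|(t,q)\,dq\le Ca^{5/4}\varepsilon . \tag{6.1}
$$

**The chain reaches size $a\varepsilon$.** Put
$$
\mu(q)=\int_{t_1}^T\frac{\varepsilon\xi}p\,\mathbf 1_{\mathcal P_t\cap\mathcal R_t}\,g\,dt .
$$
Consider $q$ with $s_1+1\le k\le s_0+C$ and $|\xi-\eta|\le CK$. Its resonant time interval lies in $(t_1,T)$ and contains $\{|t-\xi/k|\le cT/K^3\}$. This interval carries a fraction at least $1-C/K$ of the integral (2.2).

By (4.2), every input $\mathcal Mg(t,q)$ occurs while $-2b\le j_t(q)<-1/(2b)$, hence before resonance. The period during which $|j_t(q)|\le2b$ has length at most $CT/K$, and $p\le CT^2$ during it. The viscous factor over this period is therefore at least $1-C/K$. For the initial seed, the viscous factor is at least $e^{-C\nu\eta^2T}\ge c$. Duhamel's formula and (4.3) now give
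$$
\mu(q)\ge c\gamma_0(q)+\Big(1-\frac CK\Big)\int_{k''<0}\frac{\pi K^2}{k'^2}\,|k''|\,\rho(q'')\,\mu(q')\,dq'. \tag{6.2}
$$

Let $A_-(k)=A(k)e^{-C_2k/K}$ with $C_2$ large. By (2.3), (2.4) and the Lipschitz bound on $\Lambda$,
$$
\Big(1-\frac CK\Big)\frac{\pi K^2}{k'^2}\int_{k''<0}|k''|\,\rho(q'')\,A_-(k'+k'')\,dq''\ge A_-(k')
$$
for $s_1+1+b\le k'\le s_0+C$. Multiply (6.2) by $A_-(k)$ and integrate over $k\ge s_1+1$. We obtain
$$
\int_{k\ge s_1+1}A_-\mu\ \ge\ ca\varepsilon+\int_{k\ge s_1+1+b}A_-\mu .
$$
Consequently,
$$
\int_Q\mu\ge ca\varepsilon,\qquad Q=\{s_1+1\le k<s_1+1+b,\ |\xi-\eta|\le CK\},\qquad |Q|\le CK. \tag{6.3}
$$
A mode receives no input while $|j_t|\le1/(2b)$, and viscosity changes it by a factor $1+O(1/K)$ during that time. By (2.2),
$$
g(t,q)\ge c\mu(q)\qquad\text{if }q\in Q,\ t\le T,\ |j_t(q)|\le1/(2b). \tag{6.4}
$$
We take $a$ small enough that the error (6.1) is negligible against each lower bound $ca\varepsilon$ below. Note that $\hat f=h$ at all the frequencies involved.

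**Proof of (a).** By (6.3), there is $k_*\in[s_1+1,s_1+1+b]$ such that
$$
Q_*=Q\cap\{|k-k_*|\le1/(8b)\}\qquad\text{satisfies}\qquad\int_{Q_*}\mu\ge ca\varepsilon .
$$
Put $t_*=\eta/k_*\in[T/2,T]$. Choose a smooth function $0\le\chi_0\le1$, equal to $1$ on $[-1,1]$ and supported in $[-2,2]$. Define
$$
\Theta(q)=\chi_0\big(8b(k-k_*)\big)\,\chi_0\big(2K^2(n-1)\big).
$$
This function equals $1$ on $Q_*$. Its support lies in $\mathcal P_{t_*}\cap\{|j_{t_*}|\le1/(2b)\}$. By (6.1), (6.4) and $g\ge0$,
$$
\operatorname{Re}\int\Theta\,\hat f(t_*)\,dq\ge ca\varepsilon,\qquad \int_{Q}|\hat f(t_*)|\,dq\ge ca\varepsilon . \tag{6.5}
$$
The inverse Fourier transform of $\Theta$ has $L^1$ norm at most $C$. Both $\operatorname{supp}\Theta$ and $Q$ lie in $\{k>s_1\}$. The change of variables from $\omega$ to $f$ preserves $L^p$ norms and the $k$-spectrum. So the first inequality in (6.5) gives the $L^\infty$ bound in (a). The second gives the $L^2$ bound, by Cauchy–Schwarz.

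**Proof of (b).** For the datum $\varepsilon F$, estimate (6.1) holds with $g=0$. The first integral in (6.5) is then $O(a^{5/4}\varepsilon)$. Subtracting it from the integral for $\omega$ proves (b).

**Proof of (c).** Let $\Omega=\{(t,q):q\in Q,\ |t-\xi/k|\le1\}$. Its times lie in $[T/2,T]$, and $|\Omega|\le CK$. By (6.1), (6.3) and (6.4),
$$
\iint_\Omega|\hat f|\ge ca\varepsilon . \tag{6.6}
$$
In the moving frame, the Fourier transform of $u_2$ has modulus $|k||\hat f|/p$, which is at least $c|\hat f|/K$ on $\Omega$. Cauchy–Schwarz gives the space-time bound.

On the cylinder, $k$ takes at most $b+1$ values in $Q$, and $\xi/k=\eta/k+O(1)$. The projection of $\Omega$ to the time axis thus has measure at most $C$. This gives the bound on the supremum.

**The case $\nu=0$.** The datum, $T$ and $Q$ do not depend on $\nu$. As $\nu\to0$, the velocities converge in $C([0,T];L^2)$, so $\hat f$ converges in $C([0,T];L^2_{\rm loc})$. Along a subsequence on which $k_*$ converges, (6.5), (6.6) and the estimate used for (b) pass to the limit.

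Absorbing the fixed number $a$ into $c$ completes the proof. ∎

## 7. Proofs of the corollaries

**Corollary 2.** Item 1 follows from the results of [MZ, LLZ] stated in Section 1.1.

Take $N$ large in terms of $m$. Since $\langle k^{-1}\rangle^4k^N$ is a polynomial, the datum of Theorem 1 satisfies $\|\omega_{\rm in}\|_{\mathcal X}\le C_0\varepsilon$ on either domain. Part (a) gives
$$
\mathcal A(C_0\varepsilon,\nu)\ge cK^{1/2}.
$$
For item 2, take $C_0\varepsilon=\nu^\beta$ and $K=\nu^{-3\delta}$, where $0<3\delta<\min(c\beta,(1-3\beta)/5)$. For item 3, take $K=C|\log\nu|$ and $\varepsilon=C'\nu^{1/3}K^{5/3}$. ∎

The other two corollaries use a standard compactness fact. Consider solutions with fixed $\nu$, on $\mathbb D$ or on domains exhausting it, with $u$ bounded in $L^\infty_tH^1$ and $\omega$ bounded in $L^\infty$ on a finite time interval. The vorticity equation makes $\omega$ precompact in $C_tH^{-1}_{\rm loc}$, so one can pass to the limit in $u\omega$. By uniqueness, if the initial velocities converge weakly to a field in $H^3(\mathbb D)$, then the solutions converge weakly at each time to the solution with that datum. In both applications, the required bounds follow from the energy and enstrophy inequalities and the maximum principle.

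**Corollary 3.** Equation (1.1) is invariant under
$$
\omega(t,x,y)\mapsto\omega(t,x+Yt,y+Y). \tag{7.1}
$$
Apply (7.1) to the half-plane solutions and let $Y\to\infty$. They converge weakly to the planar solution of Theorem 1. Lower semicontinuity of the norm proves the claim. ∎

**Corollary 4.** Let $S_M$ be the set of divergence-free data in $H^m$ such that $t\log t\,\|u_2(t)\|_{L^2}\le M$ for all $t\ge2$. This set is weakly sequentially closed. By (7.1), it is invariant under translation in $y$.

Suppose $S_M$ contains the ball with center $v$ and radius $r$. If $\|u_{\rm in}\|_{H^m}<r$, then $u_{\rm in}+v(x,y-Y)\in S_M$ for every $Y$. Letting $Y\to\infty$ gives $u_{\rm in}\in S_M$. Thus $S_M$ contains a ball centered at zero.

However, Theorem 1(c) with $K=C\log(1/\varepsilon)$ gives data of size $O(\varepsilon)$ and a time $t\approx K/\varepsilon$ with
$$
t\log t\,\|u_2(t)\|_{L^2}\ge c\sqrt{\log(1/\varepsilon)} .
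$$
This is a contradiction for small $\varepsilon$. Each $S_M$ is therefore closed and nowhere dense, and Baire's theorem applies. ∎
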